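\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, xcolor, a4wide}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[noabbrev,capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\definecolor{darkblue}{rgb}{0,0,0.7}
\newcommand{\defn}[1]{\textsl{\color{darkblue} #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ssm}{\smallsetminus}
\newcommand{\rules}{\mathcal{R}}
\newcommand{\diag}{\mathcal{D}}
\newcommand{\cube}{\mathcal{C}}
\newcommand{\bad}{\mathcal{X}}

\title{The query complexity of testing submodularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

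\begin{document}

\begin{abstract}
We consider the problem of telling, from few of its values, whether a function on the subsets of an $n$-element set is submodular or far from every submodular function.
Seshadhri and Vondr\'ak solved it with $2^{O(\sqrt{n} \log n)}$ queries at any constant distance, and asked whether polynomially many queries suffice.
We prove that $2^{\Omega(\sqrt{n})}$ queries are necessary at some constant distance, even for adaptive testers with two-sided error, and even for monotone functions with polynomially bounded integer values.
In particular, there is no polynomial tester, and checking random facets of the submodular cone is optimal up to a logarithmic factor in the exponent.
The proof rests on a rigidity property of the deformation cones of graphical zonotopes.
\end{abstract}

\maketitle


\section*{Introduction}

A real function $f$ on the subsets of an $n$-element set is \defn{submodular} if $f(A) + f(B) \ge f(A \cup B) + f(A \cap B)$ for all~$A$ and~$B$.
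Cut functions of graphs, rank functions of matroids and entropies of random vectors are classical examples.
These functions have been central in combinatorial optimization since the work of Edmonds~\cite{Edmonds}.
They form the \defn{submodular cone}, which parametrizes the deformations of the permutahedron~\cite{Postnikov} and has one facet for each square of the $n$-dimensional cube.

Algorithms usually access a submodular function through an oracle for its values, and one would like to check that such an oracle deserves to be trusted.
An \defn{$\varepsilon$-tester} is a randomized algorithm that distinguishes submodular functions from functions that cannot be made submodular by changing a fraction~$\varepsilon$ of their values.
Parnas, Ron and Rubinfeld~\cite{PRR} gave efficient testers for the analogous property of two-dimensional arrays.
Seshadhri and Vondr\'ak~\cite{SV} treated set functions, and asked whether there is an $\varepsilon$-tester whose number of queries is polynomial in~$n$ and~$1/\varepsilon$.

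They proved that it is enough to check $(1/\varepsilon)^{O(\sqrt{n} \log n)}$ random squares.
They also showed that this particular tester needs at least about $(1/\varepsilon)^{4.8}$ queries for some very small~$\varepsilon$, that minimal obstructions to extending a partial function can be exponentially large, and that testing monotonicity reduces to testing submodularity.
The best lower bound for general testers that we are aware of is the bound~$\Omega(n)$ of Blais, Brody and Matulef~\cite{BBM}.
Monotonicity cannot give more, since it is testable with $O(n/\varepsilon)$ queries~\cite{CS}.
Efficient testers are known in other settings, namely for functions with a bounded integer range~\cite{RY}, and when the Hamming distance is replaced by an $\ell_p$ distance~\cite{FV, BB}.

Our main result (Theorem~\ref{thm:main}) answers the question of Seshadhri and Vondr\'ak in the negative: for some absolute constant~$\varepsilon > 0$, every $\varepsilon$-tester makes $2^{\Omega(\sqrt{n})}$ queries.
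Together with their upper bound, this determines the logarithm of the query complexity up to a factor~$O(\log n)$.

The starting point is the description by Padrol, Pilaud and Poullot~\cite{PPP} of the deformation cone of a graphical zonotope as a face of the submodular cone.
In this face, the squares in the direction of a non-edge are tight, and these equalities carry information from one place of the cube to another.
The squares in the direction of an edge can instead be loosened at will with a cut function.
We use the second fact to glue functions from two different graphical faces, so that one of them is squeezed between two others.
We use the first to show that this structure survives the corruption of a constant fraction of the values.
As a result, submodularity can enforce exponentially many Horn rules, none of which can be switched off cheaply.

It is known that satisfying a fixed formula can be hard to test~\cite{BHR}, including for Horn formulas~\cite{BY}.
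We need a hard formula whose rules are recognized by a circuit of size logarithmic in the number of variables, so we construct one.
It combines standard tools: secret sharing with polynomials~\cite{Shamir, FY}, distance amplification with expanders~\cite{ABNNR}, and iterated error reduction~\cite{Spielman}.
Randomized codes that hide the message from a reader of few symbols appear in~\cite{DGR}.

\cref{sec:preliminaries} collects what we need on submodular functions (\cref{subsec:submodular}), graphical faces (\cref{subsec:graphical}), and rules and expanders (\cref{subsec:rules}).
In \cref{sec:hard}, we turn rules into set functions (\cref{subsec:construction}), bound the distance of these functions to the submodular cone (\cref{subsec:distance}), build a hard system of rules (\cref{subsec:hardRules}), and derive the lower bound (\cref{subsec:main}).


\section{Preliminaries}
\label{sec:preliminaries}


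\subsection{Submodular functions and testers}
\label{subsec:submodular}

We write $[N] := \{1, \dots, N\}$ and $S + u := S \cup \{u\}$.
The \defn{density} of a subset of a finite set is its measure for the uniform distribution.
For $f : 2^V \to \R$, distinct $u, v \in V$, and a set $S$ avoiding the elements involved, let
\[
\partial_u f(S) := f(S+u) - f(S)
\qquad\text{and}\qquad
\square_{uv} f(S) := \partial_u f(S) - \partial_u f(S+v).
\]
The function $f$ is submodular if and only if it satisfies all \defn{square inequalities} $\square_{uv} f(S) \ge 0$, that is, if and only if every $\partial_u f$ is non-increasing.

Let $n := |V|$.
A function is \defn{$\varepsilon$-far} if it differs from every submodular function on more than $\varepsilon 2^n$ sets.
An \defn{$\varepsilon$-tester} queries values of~$f$, accepts with probability at least~$2/3$ if $f$ is submodular, and rejects with probability at least~$2/3$ if $f$ is $\varepsilon$-far.
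Each query may depend on the previous answers, and we count the queries in the worst case.


\subsection{Graphical faces}
\label{subsec:graphical}

Let $G$ be a graph on~$V$.
We call a function $f : 2^V \to \R$ \defn{$G$-local} if it is a sum of functions each of which depends only on the intersection of its argument with one clique of~$G$.
By~\cite[Prop.~2.4 and Thm.~2.5]{PPP}, the submodular $G$-local functions form, up to normalization, the deformation cone of the graphical zonotope of~$G$.

Let $e_G(S)$ be the number of edges of~$G$ inside~$S$.
Up to a modular function, $-2e_G$ is the sum of the cut vectors of the edges of~$G$, which serve in~\cite[Thm.~2.6]{PPP} to separate the facets of this cone.
We only need the following elementary part of this picture.

\begin{lemma}
\label{lem:local}
For any graph $G$ on~$V$:
\begin{enumerate}[(i)]
\item If $f$ is $G$-local, then $\partial_u f(S)$ depends only on which neighbors of~$u$ belong to~$S$. In particular, $\square_{uv} f = 0$ when $\{u,v\}$ is not an edge.
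\item The function $\square_{uv} (-e_G)$ is constant, equal to~$1$ if $\{u,v\}$ is an edge and to~$0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the cliques containing~$u$ contribute to~$\partial_u f$, and $\partial_u e_G(S)$ is the number of neighbors of~$u$ in~$S$.
\end{proof}

Consider pairwise disjoint subsets $U, B_0, \dots, B_k$ of~$V$, and let $B := B_0 \cup \dots \cup B_k$.
We say that $g : 2^V \to \R$ \defn{splits} at $A \subseteq B$ if
\begin{equation}
\label{eq:split}
\sum_{r=0}^k \big( g(U \cup (A \cap B_r)) - g(U) \big) = g(U \cup A) - g(U).
\end{equation}

\begin{example}
\label{exm:split}
If no edge of~$G$ joins two different sets~$B_r$, then a clique meets at most one of them.
Hence a $G$-local function splits at every $A \subseteq B$.
\end{example}

For a submodular function, all these equalities follow from a single one, which involves only $k+3$ values.

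\begin{lemma}
\label{lem:split}
A submodular function that splits at~$B$ splits at every $A \subseteq B$.
\end{lemma}

\begin{proof}
When an element $u \in B_r$ is added to~$A$, the left side of~\eqref{eq:split} minus its right side increases by $\partial_u g(U \cup (A \cap B_r)) - \partial_u g(U \cup A) \ge 0$.
This difference is thus non-decreasing in~$A$, and it vanishes at~$\varnothing$ and at~$B$.
\end{proof}


\subsection{Rules and expanders}
\label{subsec:rules}

Call \defn{labels} the elements of $\Lambda := \{0,1\}^m$.
A \defn{rule system} with $k$ premises is a set $\rules \subseteq \Lambda^{k+1}$.
A set $T \subseteq \Lambda$ is \defn{closed} if $y_1, \dots, y_k \in T$ implies $y_0 \in T$ for every $(y_0, y_1, \dots, y_k) \in \rules$.
It is \defn{$\delta$-generating} if its density is at most~$1/2$ and $\Lambda$ is the only closed set~$T'$ with $|T \ssm T'| \le \delta |\Lambda|$.

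Our rule systems will be recognized by small Boolean circuits, whose gates have at most two inputs.
We use the usual translation of a circuit into local constraints.
After inserting copy gates, which multiplies the size by a constant, every input and every gate feeds at most two gates.
Introduce one \defn{auxiliary bit} per gate.
The \defn{penalty} of an assignment of the input and auxiliary bits is the number of gates whose bit is not correctly computed from the bits feeding them, plus one if the bit of the output gate is~$0$.
An input is accepted if and only if some choice of the auxiliary bits has penalty~$0$.
Each term of the penalty involves at most three bits, each input bit occurs in at most two terms, and each auxiliary bit in at most three.

Finally, we recall the spectral bound for the expanders of Margulis, Gabber and Galil.

\begin{proposition}[{\cite[Sect.~8]{HLW}}]
\label{prop:expander}
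For $P \ge 1$, consider the eight permutations of~$(\Z/P\Z)^2$ sending $(z,z')$ to
\[
(z \pm 2z', z'), \qquad (z \pm (2z'+1), z'), \qquad (z, z' \pm 2z), \qquad (z, z' \pm (2z+1)).
\]
The operator averaging over these permutations has $\ell_2$ norm at most~$5\sqrt{2}/8$ on the functions of mean zero.
\end{proposition}


\section{Hard set functions}
\label{sec:hard}

We reduce the problem of distinguishing closed sets from $\delta$-generating sets to testing submodularity, and then show that the former problem can be hard.
Throughout \cref{subsec:construction,subsec:distance}, we fix $k \ge 1$ and $0 < \delta < 1/2$, and we consider rule systems $\rules \subseteq \Lambda^{k+1}$ recognized by circuits of size~$O(m)$, with $m$ sufficiently large.


\subsection{From rules to set functions}
\label{subsec:construction}

Let $\diag \subseteq \Lambda^{k+1}$ be the set of tuples such that $y_0 = y_r$ for some $r \in [k]$.
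It is also recognized by a circuit of size~$O(m)$.
Give the circuits for $\rules$ and~$\diag$ the same input bits and disjoint auxiliary bits, and index all these bits by~$[N]$, so that $N = \Theta(m)$.
The input bits form $k+1$ \defn{rows} $R_0, \dots, R_k \subseteq [N]$ of size~$m$.
For $y \in \{0,1\}^N$, we write $y_r \in \Lambda$ for the restriction of~$y$ to~$R_r$, and $s_\rules(y)$ and~$s_\diag(y)$ for the two penalties.

Given $T \subseteq \Lambda$, define three functions on~$\{0,1\}^N$ by
\[
\theta_0(y) := k + s_\rules(y),
\qquad
\theta_1(y) := \one_{y_0 \notin T} + \sum_{r=1}^k \one_{y_r \in T},
\qquad
\theta_2(y) := 1 - s_\diag(y).
\]

\begin{lemma}
\label{lem:sandwich}
If $T$ is closed, then $\theta_0 \ge \theta_1 \ge \theta_2$.
\end{lemma}

\begin{proof}
Since $0 \le \theta_1 \le k+1$, each inequality is clear when the corresponding penalty is positive.
If $s_\rules(y) = 0$, then $(y_0, \dots, y_k)$ is a rule, so one of the $k+1$ terms of~$\theta_1(y)$ vanishes.
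If $s_\diag(y) = 0$, then $y_0 = y_r$ for some $r \in [k]$, so one of these terms equals~$1$.
\end{proof}

Let $H_0 = H_2$ be the graph on~$[N]$ joining two bits when they occur in a common term of one of the penalties.
Its degrees are at most~$8$.
Let $H_1$ be the graph on~$[N]$ joining two bits when they lie in the same row.
The auxiliary bits are isolated in~$H_1$.

We now replace each bit by a parity.
Let $V$ be the disjoint union of $N$ sets $V_1, \dots, V_N$ of size~$N$, and for $S \subseteq V$ let
\[
y(S) := \big( |S \cap V_i| \bmod 2 \big)_{i \in [N]} \in \{0,1\}^N.
\]
For $\beta \in \{0,1,2\}$, let $G_\beta$ be the graph on~$V$ in which distinct $u \in V_i$ and $v \in V_j$ are adjacent when $i = j$ or $\{i,j\}$ is an edge of~$H_\beta$.
By construction, $S \mapsto \theta_\beta(y(S))$ is $G_\beta$-local.

Our ground set is $V \sqcup \{a, b, b'\}$, of size $n := N^2+3$.
Let $G_*$ be the graph on this set whose edges are $\{b,b'\}$ and all pairs with one element in $\{a,b,b'\}$ and the other in~$V$.
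For $Z \subseteq \{a,b,b'\}$ and $S \subseteq V$, set $\beta := |Z \cap \{b,b'\}|$ and
\begin{equation}
\label{eq:f}
f_T(Z \cup S) := \one_{a \in Z} \, \theta_\beta(y(S)) - 4n \, e_{G_\beta}(S) - 20 n^3 \, e_{G_*}(Z \cup S).
\end{equation}
For fixed~$Z$, the function $S \mapsto f_T(Z \cup S)$ is $G_\beta$-local.
Moreover, for $Z \subseteq \{b,b'\}$ we have
\begin{equation}
\label{eq:marginal}
\partial_a f_T(Z \cup S) = \theta_{|Z|}(y(S)) - 20n^3 |S|.
\end{equation}
The values of~$f_T$ are integers of size~$O(n^4)$, and each of them is determined by at most $k+1$ membership queries to~$T$.

\begin{proposition}
\label{prop:closed}
If $T$ is closed, then $f_T$ is submodular.
\end{proposition}

\begin{proof}
As $|\theta_\beta| = O(N)$, we may assume that $|\theta_\beta| \le n$.
We check that $\square_{uv} f_T \ge 0$ for each pair~$\{u,v\}$, using Lemma~\ref{lem:local}.
\begin{itemize}
\item For $\{a,b\}$ and $\{a,b'\}$, this follows from~\eqref{eq:marginal} and Lemma~\ref{lem:sandwich}.
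\item For $u, v \in V$, the set~$Z$ is the same at the four corners of the square. We get~$0$ if $\{u,v\}$ is not an edge of~$G_\beta$. Otherwise, the first term of~\eqref{eq:f} contributes at least~$-4n$, the second~$4n$, and the third~$0$.
\item The remaining pairs are the edges of~$G_*$. The sum of the first two terms of~\eqref{eq:f} is at most~$5n^3$ in absolute value, so it contributes at least~$-20n^3$. The third term contributes~$20n^3$. \qedhere
\end{itemize}
\end{proof}


\subsection{The distance to the submodular cone}
\label{subsec:distance}

A \defn{transversal cube} is given by a set $U \subseteq V$ and one element $v_i \in V_i \ssm U$ for each $i \in [N]$.
It consists of the sets $U_I := U \cup \{v_i \mid i \in I\}$ for $I \subseteq [N]$.
The map $S \mapsto y(S)$ is a bijection from any transversal cube to~$\{0,1\}^N$.
The next lemma provides a transversal cube in which every edge lies between two uncorrupted parallel edges, usually outside the cube.

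\begin{lemma}
\label{lem:cube}
For any $p \ge 1$ and $\gamma > 0$, there is $\varepsilon_1 > 0$ such that the following holds for all large~$N$.
Let $\bad \subseteq 2^V$ have density at most~$\varepsilon_1$, let $I_1, \dots, I_p \subseteq [N]$, and let $H$ be a graph on~$[N]$ with degrees at most~$8$.
Denote by $J_i$ the set formed by $i$ and its neighbors in~$H$.
Then there is a transversal cube~$\cube$ such that:
\begin{enumerate}[(a)]
\item the density of $\bad \cap \cube$ in~$\cube$ is at most~$\gamma$,
\item none of $U_{I_1}, \dots, U_{I_p}$ belongs to~$\bad$,
\item for any $i \in [N]$ and $S \in \cube$ with $v_i \notin S$, there are sets $S^- \subseteq S \subseteq S^+$ which agree with~$S$ on $\bigcup_{j \in J_i} V_j$ and such that none of $S^-$, $S^- + v_i$, $S^+$, $S^+ + v_i$ belongs to~$\bad$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose independently, for each $i \in [N]$, a uniform ordering of~$V_i$ and a binomial variable~$c_i$ with parameters $N-3$ and~$1/2$.
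For $t \in \{0, \dots, N\}^N$, let $S(t)$ consist of the first $t_i$ elements of each~$V_i$, and let $\chi(t) := \one_{S(t) \in \bad}$.
Writing $\one_J$ for the characteristic vector of $J \subseteq [N]$, we will show that
\[
\cube := \big\{ S(c + \one_{[N]} + \omega) \;\big|\; \omega \in \{0,1\}^N \big\}
\]
has the three properties with positive probability.

We first claim that, for any fixed $o \in \{0,1,2,3\}^N$,
\begin{equation}
\label{eq:typical}
\E \, \chi(c+o) \le \varepsilon_2 := e^{32} \sqrt{\varepsilon_1}.
\end{equation}
Indeed, $S(c+o) \cap V_i$ can be sampled as follows: pick a uniform ordered triple of distinct elements of~$V_i$, include the first~$o_i$, exclude the other $3-o_i$, and toss a fair coin for each remaining element.
Its likelihood ratio with respect to the uniform distribution is therefore the average, over all triples, of $8$ times the indicator of the prescribed pattern.
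The product of two such terms has mean~$1$ if the triples are disjoint, and at most~$8$ otherwise.
Two random triples meet with probability at most~$9/N$, so the likelihood ratio has second moment at most $1 + 63/N$.
By independence, that of~$S(c+o)$ has second moment at most~$e^{63}$, and \eqref{eq:typical} follows from the Cauchy--Schwarz inequality.
Consequently, (a) fails with probability at most~$\varepsilon_2/\gamma$, and (b) with probability at most~$p \varepsilon_2$.

We now look for the sets~$S^-$.
A direct union bound over~$i$ would be too weak, so we use orthogonality.
For $t \in \{0, \dots, N-1\}^N$, let $\mu(t)$ be the mean of~$\chi$ on the box $t + \{0,1\}^N$.
For $J \subseteq [N]$ and $\omega \in \{0,1\}^J$, let $\varphi_J(t, \omega)$ be the mean of~$\chi$ on the face $t + \omega + \{0,1\}^{[N] \ssm J}$ of this box.
Let $\sigma_J(t)$ be the variance of~$\varphi_J(t, \omega)$ for a uniform~$\omega$.
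In terms of the Fourier coefficients $\widehat{\chi}_t(I)$ of~$\chi$ on the box, we have
\[
\sigma_J(t) = \sum_{\varnothing \ne I \subseteq J} \widehat{\chi}_t(I)^2
\qquad\text{and}\qquad
\mu(t) = \sum_{I \subseteq [N]} \widehat{\chi}_t(I)^2.
\]
A non-empty set~$I$ is contained in~$J_i$ for at most $9$ indices~$i$, so that
\begin{equation}
\label{eq:parseval}
\sum_{i \in [N]} \sigma_{J_i}(t) \le 9 \, \mu(t).
\end{equation}

Let $\Omega$ be the event that $c_j + 1 \le 5N/8$ for all~$j$.
Its probability tends to~$1$ by Hoeffding's inequality.
For $N \ge 12$ and $1 \le l \le 5N/8$, we have
\[
\Pr[c_j = l-1] = \frac{l}{N-2-l} \Pr[c_j = l] \le 3 \Pr[c_j = l].
\]
Since $|J_i| \le 9$ and $c$ is independent of the orderings, it follows that $\E [ \one_\Omega \, \sigma_{J_i}(c + \one_{J_i}) ] \le 3^9 \, \E \, \sigma_{J_i}(c)$.
Summing over~$i$ and using \eqref{eq:typical} and~\eqref{eq:parseval}, we obtain
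\[
\E \, \mu(c) \le \varepsilon_2
\qquad\text{and}\qquad
\E \Big[ \one_\Omega \sum_{i \in [N]} \sigma_{J_i}(c + \one_{J_i}) \Big] \le 3^{11} \varepsilon_2.
\]
By Markov's inequality, except with probability $O(\varepsilon_2) + o(1)$, we thus have $\mu(c) \le 2^{-15}$ and $\sigma_{J_i}(c + \one_{J_i}) \le 2^{-15}$ for all~$i$ simultaneously.

Assume that this is the case, fix~$i$, and let $J := J_i$.
The function $\varphi := \varphi_J(c + \one_J, \cdot)$ satisfies
\[
\varphi(0) = \varphi_J(c, \one_J) \le 2^9 \mu(c) \le 1/64,
\]
and each of its values is within $\sqrt{2^9 \cdot 2^{-15}} = 1/8$ of its mean.
Hence all its values are smaller than~$1/2$.
Consider $S = S(c + \one_{[N]} + \omega)$ with $\omega_i = 0$, and let $\omega_J$ be the restriction of~$\omega$ to~$J$.
As $\varphi(\omega_J) + \varphi(\omega_J + \one_{\{i\}}) < 1$, there is $\omega' \in \{0,1\}^{[N] \ssm J}$ such that $\chi$ vanishes both at $t := c + \one_J + \omega_J + \omega'$ and at $t + \one_{\{i\}}$.
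The set $S^- := S(t)$ agrees with~$S$ on~$V_j$ for $j \in J$, and it is contained in~$S$ because $t_j \le c_j+1$ for $j \notin J$.

The sets $S^+$ are obtained by symmetry.
Reversing the orderings and replacing each $c_i$ by $N-3-c_i$ preserves the distribution and replaces the members of~$\cube$ by their complements, so it suffices to apply the same argument to the complements of the members of~$\bad$.

The total probability of failure is at most $\varepsilon_2/\gamma + p \varepsilon_2 + O(\varepsilon_2) + o(1)$, which is smaller than~$1$ for $\varepsilon_1$ small and $N$ large.
\end{proof}

\begin{proposition}
\label{prop:far}
There is $\varepsilon > 0$, depending only on $k$ and~$\delta$, such that $f_T$ is $\varepsilon$-far whenever $T$ is $\delta$-generating.
\end{proposition}

\begin{proof}
Take $\varepsilon_1$ from Lemma~\ref{lem:cube} for $p := k+3$ and $\gamma := \delta/(k+2)$, and let $\varepsilon := \varepsilon_1/8$.
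Suppose that a submodular function~$g$ differs from~$f_T$ on at most $\varepsilon 2^n$ sets.
For $Z \subseteq \{a,b,b'\}$ and $S \subseteq V$, let
\[
\zeta_Z(S) := g(Z \cup S) - f_T(Z \cup S).
\]
The family~$\bad$ of sets~$S$ such that $\zeta_Z(S) \ne 0$ for some~$Z$ has density at most~$\varepsilon_1$.
Let $\cube$ be the cube given by Lemma~\ref{lem:cube} for this family, the graph~$H_0$, and the $k+3$ sets $\varnothing$, $R_0, \dots, R_k$ and $R_0 \cup \dots \cup R_k$.
We describe the functions~$\zeta_Z$ on~$\cube$, and then extract from them a closed set that contradicts the assumption on~$T$.

Fix $Z$, let $\beta := |Z \cap \{b,b'\}|$, and let $i \in [N]$ be such that $J_i$ contains all neighbors of~$i$ in~$H_\beta$.
For $S \in \cube$ with $v_i \notin S$, take $S^-$ and~$S^+$ as in~(c).
Submodularity gives
\[
\partial_{v_i} g(Z \cup S^-) \ge \partial_{v_i} g(Z \cup S) \ge \partial_{v_i} g(Z \cup S^+).
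\]
In the two outer terms we may replace $g$ by~$f_T$, and both then equal $\partial_{v_i} f_T(Z \cup S)$ by Lemma~\ref{lem:local}\,(i).
Therefore $\partial_{v_i} \zeta_Z = 0$ on~$\cube$.

If $\beta \in \{0,2\}$, this applies to all $i \in [N]$.
Since $\zeta_Z(U) = 0$ by~(b), the function $\zeta_Z$ vanishes on the whole of~$\cube$.

If $\beta = 1$, it applies to all auxiliary bits, so that $\zeta_Z(S)$ depends only on the labels $y(S)_0, \dots, y(S)_k$ for $S \in \cube$.
Let $B_r := \{v_i \mid i \in R_r\}$ and $B := B_0 \cup \dots \cup B_k$.
The function $f_T(Z \cup \cdot)$ splits at all subsets of~$B$ by Example~\ref{exm:split}.
By~(b), the function $g(Z \cup \cdot)$ splits at~$B$, hence at all its subsets by Lemma~\ref{lem:split}.
Thus $\zeta_Z$ is, on~$\cube$, a sum of $k+1$ functions each depending on a single label.

In particular, there are functions $\eta_0, \dots, \eta_k : \Lambda \to \R$ such that, for $S \in \cube$ and $y = y(S)$,
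\[
\zeta_{\{a,b\}}(S) - \zeta_{\{b\}}(S) = \eta(y_0, \dots, y_k) := \sum_{r=0}^k \eta_r(y_r).
\]
By~(a), the support of~$\eta$ has density at most~$\gamma$ in~$\Lambda^{k+1}$.
For $y^* \in \Lambda^{k+1}$, let $\lambda_r(y^*)$ be the fraction of labels whose substitution for~$y^*_r$ in~$y^*$ gives a point of this support.
The mean of $\one_{\eta(y^*) \ne 0} + \sum_r \lambda_r(y^*)$ is at most $(k+2) \gamma = \delta < 1$.
We can therefore fix $y^*$ with $\eta(y^*) = 0$ and $\sum_r \lambda_r(y^*) \le \delta$.
Subtracting the constant $\eta_r(y_r^*)$ from each~$\eta_r$ does not change~$\eta$.
After this normalization, all the~$\eta_r$ vanish outside a set $E \subseteq \Lambda$ of density at most~$\delta$.

For a label~$z$, let $u_0(z) := \one_{z \notin T} + \eta_0(z)$, and $u_r(z) := \one_{z \in T} + \eta_r(z)$ for $r \in [k]$.
By~\eqref{eq:marginal} and the above, the inequalities $\partial_a g(S) \ge \partial_a g(S+b) \ge \partial_a g(S+b+b')$ for $S \in \cube$ read
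\[
\theta_0(y) \ge \sum_{r=0}^k u_r(y_r) \ge \theta_2(y)
\qquad\text{for all } y \in \{0,1\}^N.
\]
Choosing auxiliary bits with penalty~$0$, we get
\begin{equation}
\label{eq:relaxation}
\sum_{r=0}^k u_r(y_r) \le k \quad\text{on } \rules
\qquad\text{and}\qquad
\sum_{r=0}^k u_r(y_r) \ge 1 \quad\text{on } \diag.
\end{equation}

Since $T$ has density at most~$1/2$ and $\delta < 1/2$, there is a label $w \notin T \cup E$.
It satisfies $u_r(w) = 0$ for all $r \in [k]$.
The set
\[
T' := \{ z \in \Lambda \mid u_r(z) \ge 1 \text{ for all } r \in [k] \}
\]
contains $T \ssm E$ and does not contain~$w$.
We claim that it is closed.
Let $(y_0, \dots, y_k)$ be a rule with $y_1, \dots, y_k \in T'$.
The first inequality of~\eqref{eq:relaxation} gives $u_0(y_0) \le 0$.
For $r \in [k]$, the tuple with $y_0$ in positions $0$ and~$r$ and with $w$ elsewhere lies in~$\diag$, so the second inequality gives $u_r(y_0) \ge 1 - u_0(y_0) \ge 1$.
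Hence $y_0 \in T'$, and $T$ is not $\delta$-generating.
\end{proof}


\subsection{A hard rule system}
\label{subsec:hardRules}

It remains to find rules for which closed sets and $\delta$-generating sets look alike.
We encode a message so that the rules can decode it after any small fraction of the encoding is erased, while reading $q$ symbols of the encoding reveals at most $q$ symbols of the message.

Let $d := 8^{12} = 2^{36}$ and $k := 2d$.
In the field~$\F$ with $2^{39}$ elements, fix distinct points $\alpha_1, \dots, \alpha_d$ and $\tau_1, \dots, \tau_{4d}$.
Given $h \ge 1$, let $\ell := 2h$, and for $0 \le j \le \ell$ let
\[
P_j := 2^{h + 19j}
\qquad\text{and}\qquad
L_j := (\Z/P_j\Z)^2.
\]
We call \defn{nodes} the elements of the disjoint union of the~$L_j$.
Splitting off the last $19$ binary digits of both coordinates identifies $L_{j+1}$ with $L_j \times [4d]$.
The nodes $(w,t) \in L_{j+1}$ for $t \in [4d]$ are the \defn{shares} of $w \in L_j$.
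Let $\pi_1, \dots, \pi_d$ be the permutations of~$L_j$ given by all words of length~$12$ in the eight permutations of Proposition~\ref{prop:expander}.
Averaging over them has norm at most $(25/32)^6 < 1/4$ on the functions of mean zero.

A \defn{message} is a function $x : L_0 \to \F$.
Its \defn{encoding} is the random extension of~$x$ to all nodes obtained as follows.
For $j = 0, \dots, \ell-1$ in turn, and independently for each $w \in L_j$, pick a uniform polynomial~$Q_w$ over~$\F$ of degree less than~$2d$ subject to
\[
Q_w(\alpha_i) = x(\pi_i(w)) \quad\text{for all } i \in [d],
\]
and set $x(w,t) := Q_w(\tau_t)$ for all $t \in [4d]$.

\begin{lemma}
\label{lem:hiding}
Any $q$ adaptive queries to the encoding can be simulated, with exactly the right distribution, using at most $q$ queries to the message.
\end{lemma}

\begin{proof}
Fix the values of~$x$ on $L_0, \dots, L_j$.
For $w \in L_j$, evaluation at any $d$ of the points~$\tau_t$ is a bijection from the admissible polynomials~$Q_w$ to~$\F^d$.
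We can therefore simulate access to~$L_{j+1}$ from access to~$L_j$ in the following way.
The first $d$ distinct shares of~$w$ that are requested receive independent uniform values.
If a further share of~$w$ is requested, we request the $d$ values $x(\pi_i(w))$, interpolate~$Q_w$, and use it from then on.
Repeated requests receive the same answer.

Compose these simulations for all~$j$.
Let $q_j$ be the number of original queries in~$L_j$, and let $n_j$ be the total number of distinct nodes of~$L_j$ that are requested.
Each interpolation is caused by $d+1$ nodes of~$L_{j+1}$ and requests at most $d$ nodes of~$L_j$.
Hence $n_\ell \le q_\ell$ and $n_j \le q_j + n_{j+1}$, which gives $n_0 \le q$.
\end{proof}

We now express decoding by rules.
Let $\nu := 39h$, so that $P_\ell = 2^\nu$, and let $m := 3\nu + 39$.
We read a label as a tuple $(P, z, z', \xi)$ of three $\nu$-bit integers and an element of~$\F$.
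It \defn{names} the pair $(v, \xi)$, where $v$ is the node $(z,z')$ of~$L_j$ if $P = P_j$ for some $j < \ell$ and $z, z' < P$, and the node $(z,z')$ of~$L_\ell$ in all other cases.
Every pair has a name, and those with $v \in L_\ell$ have at least $2^\nu - \ell \ge 2^{\nu-1}$ names.
Let $\rules$ consist of the tuples $(y_0, \dots, y_k)$ of the following two kinds:
\begin{enumerate}[(R1)]
\item $y_1, \dots, y_k$ name pairs $((w,t_1), \xi_1), \dots, ((w,t_k), \xi_k)$ formed with $k$ distinct shares of a node~$w$, and $y_0$ names $(\pi_i(w), Q(\alpha_i))$ for some $i \in [d]$, where $Q$ is the polynomial of degree less than~$k$ with $Q(\tau_{t_r}) = \xi_r$ for all $r \in [k]$;
\item $y_1 = \dots = y_k$ names a pair $(v, \xi)$ with $v \in L_0$ and $\xi \ne 0$, and $y_0$ is arbitrary.
\end{enumerate}

This system is recognized by a circuit of size~$O(m)$.
Indeed, $P$ is one of $P_0, \dots, P_{\ell-1}$ if and only if it has a single non-zero digit, in one of the allowed positions.
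Apart from this test, the conditions on the nodes involve a bounded number of comparisons, shifts by $19$ digits, and additions or subtractions modulo a power of two given in binary.
Each of these operations has a circuit of linear size.
The conditions on the field elements involve a bounded number of bits.

For an encoding~$x$, let $T(x) \subseteq \Lambda$ be the set of all names of the pairs $(v, x(v))$.

\begin{lemma}
\label{lem:decoding}
Let $x$ be any encoding of a message, and let $\delta := 1/(32 |\F|)$.
Then $T(x)$ is closed if the message is zero, and $\delta$-generating otherwise.
\end{lemma}

\begin{proof}
The set $T(x)$ always satisfies the rules~(R1).
If the message is zero, it contains no premise of a rule~(R2), so it is closed.

Assume now that the message is not zero.
The density of~$T(x)$ is $1/|\F| \le 1/2$.
Let $T'$ be a closed set with $|T(x) \ssm T'| \le \delta |\Lambda|$.
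Say that a node~$v$ is \defn{lost} if no name of $(v, x(v))$ belongs to~$T'$, and let $\rho_j$ be the density of the lost nodes in~$L_j$.
Since $|\Lambda| = 2^{3\nu} |\F|$ and $|L_\ell| = 2^{2\nu}$, we have $\rho_\ell \le 2 \delta |\F| = 1/16$.

We claim that $\rho_{j+1} \le 1/16$ implies $\rho_j \le \rho_{j+1}/2$.
The nodes of~$L_j$ with more than $2d$ lost shares form a set~$W$ of density $\kappa \le 2 \rho_{j+1} \le 1/8$.
For $w \in L_j$, let $\psi(w)$ be the fraction of indices $i \in [d]$ such that $\pi_i(w)$ is lost.
If $w \notin W$, then $k$ of its shares are not lost, so that $\psi(w) = 0$ by the rules~(R1).
The mean of~$\psi$ is~$\rho_j$, whence $\rho_j \le \kappa$.
Moreover, the Cauchy--Schwarz inequality and the spectral bound give
\[
\rho_j^2 \le \kappa \, \E \, \psi^2 \le \kappa \, ( \rho_j^2 + \rho_j/16 ).
\]
Thus $\rho_j \le \kappa (1/8 + 1/16) \le \rho_{j+1}/2$, as claimed.

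By induction, $\rho_0 < 2^{-\ell} = 1/|L_0|$, so no node of~$L_0$ is lost.
Since the message is not zero, the rules~(R2) give $T' = \Lambda$.
\end{proof}


\subsection{The query complexity of submodularity}
\label{subsec:main}

We can now combine the two constructions.

\begin{theorem}
\label{thm:main}
There are absolute constants $\varepsilon, c > 0$ such that, for all large~$n$, every $\varepsilon$-tester for submodularity on $n$ elements makes at least $2^{c \sqrt{n}}$ queries.
This remains true if the input is promised to be non-decreasing, to vanish on~$\varnothing$, and to take its values in $\{0, 1, \dots, n^6\}$.
\end{theorem}

\begin{proof}
Take $k$, $\delta$ and~$\rules$ from \cref{subsec:hardRules}, and $\varepsilon$ from Proposition~\ref{prop:far}.
The ground set of the functions~$f_T$ has $N^2+3 = \Theta(h^2)$ elements.
Given~$n$, choose $h = \Theta(\sqrt{n})$ such that $N^2 + 3 \le n$.
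Add elements on which~$f_T$ does not depend until there are exactly~$n$.
This preserves submodularity.
It also preserves being $\varepsilon$-far, as one sees by fixing the intersection with the new elements.
Since $f_T(\varnothing) = 0$ and $|f_T| = O(n^4)$, adding the modular function $A \mapsto C n^4 |A|$ for a large integer constant~$C$ fulfills the promise, and affects neither property.

Consider an $\varepsilon$-tester making $q$ queries.
Given a message, run the tester on the function obtained from~$f_{T(x)}$, where $x$ is a random encoding of the message.
By Lemma~\ref{lem:decoding} and Propositions~\ref{prop:closed} and~\ref{prop:far}, it accepts with probability at least~$2/3$ if the message is zero, and at most~$1/3$ otherwise.
Each value of~$f_{T(x)}$ is determined by at most $k+1$ values of~$x$.
By Lemma~\ref{lem:hiding}, the whole run can be simulated with at most $(k+1)q$ queries to the message.

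Compare the zero message with the indicator function of a uniform node $v \in L_0$, using the same random choices in the simulation.
The two runs coincide unless the first one queries~$v$, which has probability at most $(k+1)q/|L_0|$.
This probability must be at least~$1/3$, so that
\[
q \ge \frac{4^h}{3(k+1)} = 2^{\Omega(\sqrt{n})}. \qedhere
\]
\end{proof}

The submodular functions in this proof are rank functions of integer polymatroids, so the same bound applies to testing that property.
We made no attempt to optimize the constants $\varepsilon$ and~$c$, which are very small.

\begin{corollary}
\label{coro:complexity}
For every sufficiently small fixed $\varepsilon > 0$, the least number of queries of an $\varepsilon$-tester for submodularity lies between $2^{\Omega(\sqrt{n})}$ and~$2^{O(\sqrt{n} \log n)}$.
In particular, no tester has query complexity polynomial in $n$ and~$1/\varepsilon$.
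\end{corollary}

\begin{proof}
An $\varepsilon$-tester is also a tester for any larger distance, so Theorem~\ref{thm:main} gives the lower bound.
The upper bound is the theorem of~\cite{SV} that checking $(1/\varepsilon)^{O(\sqrt{n} \log n)}$ random square inequalities is an $\varepsilon$-tester.
\end{proof}

We do not know whether the factor $\log n$ is necessary.
Finally, our result shows that the facets of the submodular cone control the distance to this cone only very weakly.

\begin{corollary}
\label{coro:squares}
With $\varepsilon$ and $c$ as in Theorem~\ref{thm:main} and $n$ large, there is an $\varepsilon$-far function that violates at most a fraction $12 \cdot 2^{-c\sqrt{n}}$ of the square inequalities.
\end{corollary}

\begin{proof}
Let $\rho > 0$ be the least fraction of square inequalities violated by an $\varepsilon$-far function.
Checking $\lceil 2/\rho \rceil$ independent uniform squares is an $\varepsilon$-tester with at most $12/\rho$ queries, so that $12/\rho \ge 2^{c\sqrt{n}}$.
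\end{proof}


\end{document}
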